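\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}
\newcommand{\sM}{\mathsf M}
\newcommand{\sA}{\mathsf A}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}

\title[Accessibility and decay of correlations]{Decay of correlations for accessible diffeomorphisms with one-dimensional centre}
\author{Claude}
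\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth, volume preserving, accessible partially hyperbolic
diffeomorphism with one-dimensional centre is exponentially mixing. The manifold
may have any dimension, and nothing is assumed about pinching, dynamical coherence
or the centre exponent. Exponential mixing is therefore open and dense in this
class, and it persists under conservative perturbations of the time-one map of any
geodesic flow in negative curvature. The decay comes from an uncertainty principle
transverse to a normally hyperbolic trapped set which is only H\"older continuous.
\end{abstract}

\maketitle

\section{Statement of results}

\subsection{Introduction}
We prove that accessibility implies exponential decay of correlations for smooth
conservative partially hyperbolic diffeomorphisms with one-dimensional centre.
The basic example is the following. Let $M$ be the unit tangent bundle of a closed
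connected manifold of negative curvature, $m$ the normalized Liouville measure, and
$f_0$ the time-one map of the geodesic flow. We call an $m$-preserving
diffeomorphism $f$ \emph{exponentially mixing} if for every $\gamma\in(0,1]$ there
are $C,\kappa>0$ such that
\begin{equation}\label{e:mix}
\Big|\int g\,(\psi\circ f^l)\,dm-\int g\,dm\int\psi\,dm\Big|
\le Ce^{-\kappa l}\|g\|_{C^\gamma}\|\psi\|_{C^\gamma},\qquad l\ge0 .
\end{equation}

\begin{thm}\label{t:geo}
Every $m$-preserving $C^\infty$ diffeomorphism which is sufficiently $C^1$-close to
$f_0$ is exponentially mixing.
\end{thm}

This is a special case of Theorem \ref{t:main} below. For $f_0$ itself the result is
due to Dolgopyat \cite{D1} (for surfaces, and under pinching) and Liverani \cite{Li}.
A perturbation need not embed in a flow or preserve a contact form, and it may
stretch the centre direction.

In the qualitative theory, Burns--Wilkinson \cite{BW} and Rodriguez Hertz--Rodriguez
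Hertz--Ures \cite{RRU} showed that accessibility gives ergodicity when the centre is
one-dimensional, and \cite{BW} gives mixing. The problem of relating accessibility
to a \emph{rate} of mixing is raised in Wilkinson's survey \cite{Wi} and again in
\cite{TZ2}. Exponential rates were known under additional hypotheses, such as a
mostly contracting centre \cite{D2}, and for classes of Anosov flows: contact flows
\cite{Li}, flows with a $C^1$ stable bundle \cite{BuW}, and flows in dimension three
\cite{Ts},\cite{TZ1}.

The closest result we know is that of Tsujii--Zhang \cite{TZ2}. They treat
$C^s$-small perturbations, $s\gg1$, of the time-one map of a \emph{generic} volume
preserving Anosov flow on a \emph{three-manifold}. In the smooth conservative
setting we remove the restriction on the dimension, the genericity, and the
closeness to a flow. We stress that \cite{TZ2} also covers dissipative perturbations
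and finite smoothness, which are not considered here.

\smallskip\noindent\textbf{Notation.}
The constants $C,c>0$ may change from line to line, and $a\asymp b$ means
$cb\le a\le Cb$. We write $\|\bullet\|$ for the norm of $L^2(M,m)$,
$f_*g=g\circ f^{-1}$, and $|E|$ for the volume of a subset $E$ of a leaf.

\subsection{Motivation}
Lift $f$ to $T^*M$. The annihilator of $E^s\oplus E^u$ is invariant and plays the
role of a normally hyperbolic trapped set. For contact Anosov flows it is smooth and
symplectic, and Nonnenmacher--Zworski \cite{NZ} derive a spectral gap from that
structure alone. Their key idea is to use nothing about the motion along the trapped
set except unitarity. The gain comes from the transverse directions, observed
slightly above the uncertainty scale. A second parameter $\tilde h\gg h$ measures the
excess, and at that scale the propagator reduces to an explicit oscillatory operator.

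Our argument resembles this scheme, although no theorem of \cite{NZ} applies to a trapped set
which is only H\"older. Our transverse operator has kernel $e^{i\theta\Delta(x,y)}$.
Here $\theta$ is the frequency along the trapped set, and $\Delta$ measures the
failure of a stable--unstable quadrilateral to close. In the contact case $\Delta$ is
bilinear to leading order and the operator is a Fourier transform. In general the
difficulty is to show that $\Delta$ does not resemble a step function, without using
normal forms along the leaves.

\subsection{Assumptions and the result}
Let $M$ be a closed connected manifold of dimension $d$, with a smooth positive
probability density $m$. Let $f$ be a $C^\infty$ diffeomorphism preserving $m$. We
assume that there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$
into nonzero bundles, with $\dim E^c=1$, such that for some metric and all $p\in M$,
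\begin{equation}\label{e:ph}
\|Df|_{E^s(p)}\|<\min(1,\lambda_c(p)),\qquad
\|(Df|_{E^u(p)})^{-1}\|<\min(1,\lambda_c(p)^{-1}).
\end{equation}
Here $\lambda_c^j(p)=\|Df^j|_{E^c(p)}\|$ for $j\in\mathbb Z$, and
$\lambda_c=\lambda_c^1$. The bundles $E^s,E^u$ are tangent to foliations $W^s,W^u$.
The map is \emph{accessible} if any two points are joined by a finite concatenation
of paths lying in their leaves.

\begin{thm}\label{t:main}
If $f$ satisfies these assumptions and is accessible, then it is exponentially mixing.
\end{thm}

For one-dimensional centre, accessibility is $C^1$-open \cite{Di}, and it is
$C^\infty$-dense among conservative maps \cite{RRU}. Time-one maps of contact Anosov
flows are accessible \cite{KK}. This gives Theorem \ref{t:geo} and

\begin{cor}
Among volume preserving $C^\infty$ partially hyperbolic diffeomorphisms with
one-dimensional centre, a $C^1$-open and $C^\infty$-dense set is exponentially mixing.
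\end{cor}

The proof uses compactness and gives no value for $\kappa$.

\section{Outline of the proof of Theorem \ref{t:main}}

Fix a smooth radial bump function $\phi_0$ of integral one, and put
\[
\sM_ng(q)=\int_{T_qM}g(\exp_q(e^{-n}v))\,\phi_0(v)\,dv,\qquad \Pi_n=\sM_n-\sM_{n-1}.
\]
Thus $\Pi_n$ localizes to frequencies of size $1/h$, where $h=e^{-n}$. Let
$\|g\|_u=\|g\|+\|dg|_{E^u}\|$, and define $\|g\|_s$ in the same way. The main
estimate is

\begin{prop}\label{p:key}
There is $\beta>0$ such that for all $l\ge0$ and $n\ge1$,
\begin{equation}\label{e:key1}
|\langle\Pi_nf_*^lg,f_*^{-l}w\rangle|\le Ce^{-\beta n}(\|g\|_u+\|g\|_\infty)\|w\|_s .
\end{equation}
Moreover, for every $L$ there is $L'$ such that for $l\ge L'n$,
\begin{equation}\label{e:key2}
|\langle\Pi_nf_*^lg,f_*^{-l}w\rangle|
\le C_L(e^{-\beta n}\|g\|_u+e^{-Ln}\|g\|_\infty)\|w\|_s .
\end{equation}
\end{prop}

\noindent\textbf{Step 1.} In \S\ref{s:pre} we show that $m$ is the only invariant
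measure with absolutely continuous conditionals along both foliations. Atypical
orbits then form a set which is thin along $W^u$ or along $W^s$, and such sets are
negligible in \eqref{e:key2}.

\smallskip\noindent\textbf{Step 2.} In \S\ref{s:cl} we study the gap between a stable
and an unstable leaf. Accessibility bounds it from below. Smoothness shows that, at
most scales, it is H\"older continuous with a constant comparable to its oscillation.
For this we express the gap through the jets of stable leaves along an unstable one.
That idea comes from the templates of Tsujii \cite{Ts} and their higher order version
in \cite{EPZ}. Those works are three-dimensional and use normal forms, for which
Lemmas \ref{l:drift}--\ref{l:tail} are our substitute.

\smallskip\noindent\textbf{Step 3.} In \S\ref{s:near} we localize to boxes in which
the gap has size roughly $\zeta=h/\tilde h$. There the operator is approximately
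translation invariant in the centre direction. We apply Plancherel's theorem and an
oscillatory estimate proved in the Appendix. A renewal argument in \S\ref{s:end} then
gives the theorem.

\section{Preliminaries}\label{s:pre}

\subsection{Leaves and cubes}
We choose a smooth metric making the splitting almost orthogonal. It suffices to
treat an iterate of $f$, so we may assume that \eqref{e:ph} holds with the right hand
sides divided by $100$. We then rescale the metric, so that leaves are almost flat and
local constructions are valid up to a large fixed distance. Orientations of $E^c$ are
chosen locally. By \cite{BW}, $f$ is mixing.

We use the following standard facts, see \cite{HPS},\cite{PSW},\cite{BDV}. Local
leaves are uniformly smooth. They depend $\alpha$-H\"older continuously on the point
in every $C^K$ topology, where by interpolation $\alpha>0$ does not depend on $K$. We
also take $\alpha$ to be a H\"older exponent of $E^c$. The conditional densities of
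$m$ on local leaves are positive and H\"older. Holonomies between uniformly transverse
$C^1$ discs have Jacobians $\asymp1$, and these are $1+\cO(\rho^\alpha)$ between
parallel coordinate planes at distance $\rho$. Every statement about $W^u$ has a
counterpart for $W^s$, obtained by reversing time.

The Bowen balls in the leaves are
\[
I_j(p)=f^{-j}W^u_1(f^jp),\qquad J_j(p)=f^jW^s_1(f^{-j}p).
\]
Each unstable leaf has nested Borel partitions into \emph{cubes}, such that for a
cube $Q$ of level $j$ the set $f^jQ$ has diameter less than $1$ and contains a ball of
radius $1/40$. They are given by the construction of \cite{Ch}, applied to maximal
$1/10$-separated sets in the $j$-th images of the leaf. We write $Q_j(x)$ for the cube
of level $j$ containing $x$. Bounded distortion gives
$|Q_j(x)|\asymp|I_j(x)|\asymp|I_{j+1}(x)|$.

A Borel set $Z$ is \emph{$(u,\vartheta)$-thin} if $|Z\cap W^u_1(q)|\le\vartheta$ for
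all $q$. Sobolev embedding on leaves shows that such a set satisfies
\begin{equation}\label{e:thin}
m(Z)\le C\vartheta,\qquad
\|1_{f^iZ}\,f_*^lg\|\le C\vartheta^c\|g\|_u\quad\text{for }l\ge i .
\end{equation}

\subsection{Centre curves}
A \emph{centre curve} is a $C^1$ curve tangent to $E^c$. We do not assume that such
curves are unique.

\begin{lem}\label{l:slide}
Let $\gamma$ be a short centre curve and $q\in W^s_\loc(\gamma(0))$. There is a centre
curve $\gamma'$ starting at $q$, with $\gamma'(t)\in W^s_\loc(\gamma(t))$ and
\[
\frac{|\dot\gamma'(t)|}{|\dot\gamma(t)|}
=\prod_{j\ge0}\frac{\lambda_c(f^j\gamma(t))}{\lambda_c(f^j\gamma'(t))}
=\exp\cO\big(d(\gamma(t),\gamma'(t))^\alpha\big).
\]
\end{lem}

\begin{proof}
The union $W^s_\loc(\gamma)$ of the local stable leaves through $\gamma$ is a $C^1$
manifold tangent to $E^s\oplus E^c$, see \cite{BBI},\cite{RRU}. Peano's theorem in
this manifold gives $\gamma'$.

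The derivative is computed as in \cite{PSW}. Take an arc of $\gamma$ of length
$\epsilon\to0$ and the corresponding arc of $\gamma'$. Stop iterating at the first
time $j=\cO(\log1/\epsilon)$ when the product of the norms $\|Df|_{E^s}\|$ falls
below $\epsilon^{1+c}\lambda_c^j$. If $c$ is small, then for $i\le j$ we have
$\epsilon\lambda_c^i\le C\min(\epsilon e^{Ci},\epsilon^{-c}e^{-i})\le C\epsilon^c$.
Both arcs are therefore iterated with distortion $1+o(1)$. At time $j$ their distance
is negligible compared with their lengths, so these lengths have ratio $1+o(1)$.
\end{proof}

We refer to this operation as \emph{sliding}. It has three consequences.

\smallskip\noindent(i) Nearby local stable and unstable leaves are joined by a centre
curve, which we call a \emph{bridge}. To find one, intersect the unstable leaf with
$W^s_\loc(\gamma)$ and slide $\gamma$. Its length is comparable to the distance
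between the leaves.

\smallskip\noindent(ii) If $\gamma$ is parametrized by arc length $z$, then the area
on $W^u_\loc(\gamma)$ is comparable to the product of $dz$ and the leaf volume. This
is the coarea formula.

\smallskip\noindent(iii) Suppose that $d(f^jq,f^jp)\le30$ for $0\le j\le k$. Then a
bridge from $W^s_\loc(q)$ to $W^u_\loc(p)$ ends in $I_{k-1}(p)$. Indeed, the stable,
centre and unstable legs joining $f^jq$ to $f^jp$ are almost orthogonal, so by
induction on $j$ each is shorter than $60$.

\smallskip
We also use bounded distortion along centre curves. Let such a curve pass through $p$
and have length $\zeta$, with $\zeta\lambda_c^j(p)\le Ce^{-ck}$ for $0\le j\le k$.
Then its $j$-th image has length $\asymp\zeta\lambda_c^j(p)$, and Birkhoff sums of a
H\"older function over these times vary by $\cO(1)$ along it.

\begin{lem}\label{l:adm}
There is $c_0\in(0,1)$ such that for $a,b\ge0$, $x\in I_b(p)$ and $y\in J_a(p)$,
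\[
\dist(W^s_\loc(x),W^u_\loc(y))\max_{-a\le j\le b}\lambda_c^j(p)\le Ce^{-c_0(a+b)} .
\]
\end{lem}

\begin{proof}
At each time $j\in[-a,b]$, one of $f^jx$, $f^jy$ is within $e^{-(a+b)/2}$ of $f^jp$.
By H\"older continuity, $W^s_\loc(f^jx)$ and $W^u_\loc(f^jy)$ are then within
$Ce^{-c_0(a+b)}$ of each other. By induction on $|j|$, the image of a bridge at time
$0$ is a bridge between these leaves. Bounded distortion concludes the proof.
\end{proof}

\subsection{Large deviations}
Let $\cG^u$ be the set of invariant probability measures with absolutely continuous
conditionals on $W^u$, and define $\cG^s$ likewise. These sets are compact and convex,
and the conditional densities are $\asymp1$. Limits of time averages of measures with
bounded densities on unit unstable discs lie in $\cG^u$, see \cite[\S11.2]{BDV}. The
next proof is a variant of the julienne argument of \cite{BW}.

\begin{prop}\label{p:uniq}
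We have $\cG^u\cap\cG^s=\{m\}$.
\end{prop}

\begin{proof}
For small $\zeta$, let $b=b(p,\zeta)$ be the least integer such that
$\zeta\max_{0\le j\le b}\lambda_c^j(p)\ge e^{-c_0b}$. Define $a=a(p,\zeta)$ in the
same way using negative times. By domination, $I_b(p)$ and $J_a(p)$ have diameter
$\cO(\zeta)$. Multiplying $\zeta$ by a large constant $C$ decreases $a$ and $b$ by
$\asymp\log C$. Put
\[
\cP(p,\zeta)=\{q:\ d(q,p)\le\zeta,\ \ d(f^jq,f^jp)\le1\text{ for }-a\le j\le b\}.
\]
By (ii), (iii) and bounded distortion,
$m(\cP(p,\zeta))\asymp\zeta|I_b(p)||J_a(p)|$. If $\cP(p',\zeta)$ meets
$\cP(p,\zeta)$, then the corresponding values of $a$ and $b$ differ by $\cO(1)$, so
$\cP(p',\zeta)\subset\cP(p,C\zeta)$. Hence for each $\zeta$ there is a cover of $M$
by such sets with bounded overlap.

Let $\mu\in\cG^u\cap\cG^s$, and put
$\Theta(p,\zeta)=\mu(\cP(p,\zeta))/m(\cP(p,\zeta))$. We claim that
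\begin{equation}\label{e:Theta}
\Theta(p,\zeta)\le C\,\Theta(p',C\zeta)\qquad\text{for }p'\in W^s_1(p).
\end{equation}
Let $q\in\cP(p,\zeta)$. By (iii), $W^s_\loc(q)$ is joined to a point
$x\in I_{b-1}(p)$ by a bridge of length $\cO(\zeta)$. By Lemma \ref{l:adm},
$W^s_\loc(x)$ is joined to a point $x'\in I_{b-2}(p')$ by a bridge of length
$\cO(\zeta)$. After sliding, $x'$ is joined to a point $q'\in W^s_\loc(q)$ by a centre
path of length $\cO(\zeta)$. It follows that
$J_{a(p',\zeta)}(q')\subset\cP(p',C\zeta)$.

Thus a local stable leaf which meets $\cP(p,\zeta)$ meets it in volume at most
$C|J_a(p)|$, and meets $\cP(p',C\zeta)$ in volume at least $c|J_{a(p',\zeta)}(p')|$.
Since $\mu\in\cG^s$ and $|I_b(p)|\asymp|I_{b(p',\zeta)}(p')|$, this proves
\eqref{e:Theta}. The same argument applies to $p'\in W^u_1(p)$.

By accessibility and Baire's theorem, the points reached from a given point with some
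fixed number of legs of length at most one form a set with interior. By continuity of
the foliations and compactness, any two points are then joined by a bounded number of
such legs. So \eqref{e:Theta} holds for all $p,p'$. The bounded overlap gives some
$p'$ with $\Theta(p',C\zeta)\le C$. Hence $\Theta\le C$ everywhere, so $\mu\le Cm$,
and ergodicity gives $\mu=m$.
\end{proof}

Distances between probability measures are taken in the Wasserstein metric. The next
lemma is standard, compare \cite{D3}.

\begin{lem}\label{l:ld}
For $\epsilon>0$ there are $C,c$ such that the set of $q$ with
$\dist(\frac1\ell\sum_{0\le j<\ell}\delta_{f^jq},\cG^u)\ge\epsilon$ is
$(u,Ce^{-c\ell})$-thin.
\end{lem}

\begin{proof}
By convexity and compactness it suffices to treat the set where
$\sum_{j<\ell}\psi\circ f^j\ge0$. Here $\psi$ is Lipschitz and has negative integral
against every element of $\cG^u$. If $\ell_0$ is large, the sum of length $\ell_0$ has
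mean at most $-c\ell_0$ for every measure of bounded density on a unit unstable disc.
It varies by $\cO(1)$ on cubes of level $\ell_0$. Now apply Azuma's inequality to the
filtration by cubes of levels $0,\ell_0,2\ell_0,\dots$
\end{proof}

\section{Classical dynamics}\label{s:cl}

\subsection{Iterating smooth sections}
Let $f_*$ be a smooth linear automorphism, covering $f$, of a smooth vector bundle
over $M$. In this section $C^\nu$ means that the derivatives of order $\nu-1$ are
Lipschitz. Let $V$ be a $D$-dimensional space of $C^\nu$ sections over $W^u_1(q)$. We
write $T_q\sigma$ for the jet of order $D-1$ of $\sigma$ along the leaf, and define the
\emph{complexity}
\[
\cC(V,q)=\log\sup_{0\ne\sigma\in V}\frac{\|\sigma\|_{C^\nu(W^u_1(q))}}{|T_q\sigma|},
\qquad \cC_j(q)=\cC(f_*^jV,f^jq).
\]
All derivatives of $f^{-j}$ along unstable leaves are $\cO(e^{-j})$. Hence there is
$A_0$, independent of $\nu$, such that
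\begin{equation}\label{e:push}
\begin{gathered}
\|f_*^j\sigma\|_{C^\nu(W^u_1(f^jq))}\le C_\nu e^{A_0j}\max_{i\le\nu}
e^{-ij}\|\sigma\|_{C^i(W^u_{e^{-j}}(q))},\\
|T_{f^jq}f_*^j\sigma|\ge e^{-A_0j}|T_q\sigma| .
\end{gathered}
\end{equation}
In particular $\cC_j\le\cC_0+C_\nu+2A_0j$. We put $B=20A_0+20$ and assume that
$\nu>D+2B+2$. The next lemma uses polynomial approximation in the spirit of Yomdin
\cite{Yo}.

\begin{lem}\label{l:drift}
Suppose that $j$ is large and $\cC(V,q)\le2Bj$. Then the $e^{-2j}$-neighbourhood of
$\{x\in W^u_{e^{-j}}(q):\cC_j(x)>Bj\}$ has volume at most $Ce^{-cj}|W^u_{e^{-j}}(q)|$.
\end{lem}

\begin{proof}
Rescale $W^u_{4e^{-j}}(q)$ to unit size. Let $P_\sigma$ be the Taylor polynomial of
degree $\nu-1$ at $q$ of the rescaled section $\sigma\in V$. We have
$\|P_\sigma\|\ge ce^{-Dj}|T_q\sigma|$. So the remainder has rescaled $C^\nu$ norm at
most $Ce^{(2B+D-\nu)j}\|P_\sigma\|\le e^{-2j}\|P_\sigma\|$.

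On a $D$-dimensional space of vector valued polynomials, the jet of order $D-1$ at a
generic point is injective. Indeed, suppose that the generic ranks of the jets of
orders $i$ and $i+1$ agree. Differentiation shows that their common kernel is locally
constant, and so it is zero.

The Gram determinant $\Gamma(x)$ of this jet map is therefore a nonzero polynomial of
bounded degree. Its norm is $\asymp1$, by compactness of the Grassmannian. Hence the
$e^{-j}$-neighbourhood of $\{\Gamma\le e^{-j}\}$, which lies in
$\{\Gamma\le Ce^{-j}\}$, has volume $\cO(e^{-cj})$. Where $\Gamma(x)>e^{-j}$ we have
$|T_x\sigma|\ge e^{-j}\|P_\sigma\|$ for all $\sigma\in V$. Then \eqref{e:push} gives
$\cC_j(x)\le C_\nu+(2A_0+1)j\le Bj$.
\end{proof}

\begin{lem}\label{l:often}
Given $\epsilon,\delta>0$, there are $C_1,c$ such that the following holds for large
$n$. Let $Q$ be a cube of level $\lfloor\delta n/8\rfloor$, with
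$\cC(V,x)\le\delta n/8$ for $x\in Q$. Then for all $x\in Q$ outside a set of volume
$e^{-cn}|Q|$, we have $\cC_i(x)\le C_1$ for all but $\epsilon n$ of the times
$i\in[\delta n/4,2n]$.
\end{lem}

\begin{proof}
Let $j$ run over powers of two with $j\ge j_1$, and put $C_1=Bj_1$. Say that $x$ has a
\emph{failure} at $(i,j)$ if $\cC_i(x)\le2Bj$ and $\cC_{i+j}(x)>Bj$. By Lemma
\ref{l:drift}, the cubes of level $i+2j$ containing such points fill a proportion at
most $Ce^{-cj}$ of each cube of level $i$.

Suppose that $i\ge\delta n/4$ and $Bj<\cC_i(x)\le2Bj$. Either there is a failure at
$(i-j,j)$, or $\cC_{i-j}(x)>2Bj$. In the second case we repeat the argument at time
$i-j$, with $j$ at least doubled. All complexities up to time $i$ are at most $Bi/10$,
so the process stops before reaching time $i/2$. It yields a failure at some $(i',j')$
with $i\in[i',i'+2j']$.

If $\cC_i(x)>C_1$ for more than $\epsilon n$ times, Vitali's lemma gives failures on
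disjoint intervals $[i',i'+2j']$ with $\sum j'\ge\epsilon n/10$. A given family of
this kind has relative volume at most $\prod Ce^{-cj'}$. The sum over all families is
at most
\[
e^{-c\epsilon n/20}\Big(1+\sum_{j\ge j_1}Ce^{-cj/2}\Big)^{2n},
\]
which is exponentially small if $j_1$ is large.
\end{proof}

\subsection{Relations}\label{s:rel}
Let $\cE$ be a bundle as above with an invariant $\alpha$-H\"older field of
hyperplanes. Locally we write this field as $\ker\tau$, with $|\tau|=1$. A
\emph{relation of rank $r$} is a section $s$ of $\bigwedge^r\cE$ over an open subset
of an unstable leaf, which has decomposable values and satisfies $\iota_\tau s=0$.
Where $s\ne0$, it represents a subbundle of $\ker\tau$.

The set of points near which there is a nonvanishing $C^\nu$ relation of rank $r$ is
invariant, so it has measure $0$ or $1$. Let $r\ge0$ be the largest rank for which the
measure is $1$ for every $\nu$. We take $\nu$ so large that the measure is $0$ for
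rank $r+1$.

Let $\cC^*(q)$ be the infimum of $\cC(\mathbb Rs,q)$ over the $C^\nu$ relations $s$ of
rank $r$ on $W^u_1(q)$. It is lower semicontinuous. It is finite almost everywhere,
because $\cC^*(f^jq)<\infty$ for almost every $q$ and all large $j$.

\begin{lem}\label{l:tail}
For $\epsilon>0$ there is $c>0$ with the following property. For every $L$, the set
$\{\cC^*>\epsilon n\}$ is covered by a set of measure $\cO_L(e^{-Ln})$ and by
$\cO_L(n^2)$ sets $f^iZ$, where $0\le i\le C_Ln$ and $Z$ is $(u,Ce^{-cn})$-thin.
\end{lem}

\begin{proof}
The image of a relation is a relation. So by Lemma \ref{l:drift}, with $D=1$, the set
$Z_j=\{\cC^*\le2Bj,\ \cC^*\circ f^j>Bj\}$ is $(u,Ce^{-cj})$-thin. Clearly
\[
\{\cC^*>Bj\}\subset f^jZ_j\cup f^j\{\cC^*>2Bj\}.
\]
Iterating this inclusion indefinitely gives $m\{\cC^*>Bj\}\le Ce^{-cj}$. Iterating it
from $j\asymp\epsilon n$ up to $j\asymp C_Ln$ gives the lemma.
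\end{proof}

\subsection{A lower bound for the gap}
Put
\[
\sD_p(k)=\sup\{\dist(W^s_\loc(x),W^u_\loc(y)):\ x\in I_k(p),\ y\in J_k(p)\}.
\]

\begin{prop}\label{p:low}
There are a nonempty open set $O_0$ and $K_0\ge1$ with the following property. If $k$
is large and $\sD_p(k)\le e^{-K_0k}$, then the orbit of $p$ avoids $O_0$ for $k$
consecutive times in $[-K_0k,K_0k]$.
\end{prop}

\begin{proof}
Take $\varrho=e^{-Ck}$ such that $I_k(p)$ and $J_k(p)$ contain the leaf balls of radius
$2\varrho$. Suppose that $\sD_p(k)\le\varrho^K$, where $K$ will be chosen below.

\emph{An approximate integral surface.} This part is a quantitative form of Journ\'e's
lemma \cite{Jo}. Use exponential coordinates $(\xi,\eta,z)\in E^u\oplus E^s\oplus E^c$
at $p$. For $|\xi|,|\eta|\le\varrho$, let $S_\xi$ be the stable disc through the point
of $W^u_\loc(p)$ with first coordinate $\xi$, and define the unstable disc $U_\eta$
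symmetrically. We view these discs as graphs over balls of radius $\varrho$.

Let $F=z-R(\xi,\eta)$, where $R$ is a polynomial of bounded degree and of size
$\cO(\varrho^{1+\alpha})$ on these balls. Let $\mu$ be the supremum of $|F|$ on the
discs. On $S_\xi$ and $U_\eta$, the function $F$ agrees up to $\cO(\varrho^K)$ with
polynomials $P'_\xi(\eta)$ and $P_\eta(\xi)$ of bounded degree. These two discs come
within $\cO(\varrho^K)$ of each other over a point $(\xi,\eta)+\cO(\varrho^{1+\alpha})$.
Hence
\[
P'_\xi(\eta)=P_\eta(\xi)+\cO(\varrho^\alpha\mu+\varrho^K).
\]
By Lagrange interpolation in $\eta$, both sides agree, up to an error of the same size,
with a polynomial $R'(\xi,\eta)=\cO(\mu+\varrho^K)$. Replacing $F$ by $F-R'$ replaces
$\mu$ by $\cO(\varrho^\alpha\mu+\varrho^K)$. Starting from $F=z$, a bounded number of
steps gives $\mu=\cO(\varrho^K)$. The derivatives of $F$ along the discs are then
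$\cO(\varrho^{K-1})$.

Fix a smooth vector field $\Xi$ transverse to $E^s\oplus E^u$. Let $\omega$ be the
one-form with kernel $E^s\oplus E^u$ and $\omega(\Xi)=1$. (Both are defined up to
sign.) We have shown that
\begin{equation}\label{e:flat}
\omega=dF/dF(\Xi)+\cO(\varrho^{K-1})
\quad\text{on }W^u_{\varrho/2}(p)\cup W^s_{\varrho/2}(p).
\end{equation}

\emph{Iteration.} For $j\ge j_1=\lceil\log(2/\varrho)\rceil$, put $\sigma_j=f_*^j\,dF$
on $W^u_1(f^jp)$, and $u_j=\|\sigma_j\|_{C^\nu}/|\sigma_j(f^jp)|$. Here $\nu>2A_0+3$,
and $A_0$ is the constant in \eqref{e:push} for the bundle $T^*M$. As long as
$e^{Cj}\varrho^{K-1}$ is small, \eqref{e:flat} and bounded distortion for $f_*^j\omega$
give $\|\sigma_j\|_{C^0}\le C|\sigma_j(f^jp)|$. Then \eqref{e:push} and interpolation
give
\[
u_j\le C_\nu e^{2A_0i}(1+e^{-\nu i}u_{j-i})\le C+u_{j-i}/2
\]
for a fixed large $i$. Also $u_{j_1}\le C_Ke^{2A_0j_1}$. So there are $C',C''$,
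independent of $K$, such that $\|\sigma_j/\sigma_j(\Xi)\|_{C^\nu}\le C''$ for
$C'k\le j\le(C'+1)k$. Choose $K$ so large that for these $j$ the normalized form is
within $\varrho$ of $\omega$ on $W^u_1(f^jp)$.

Suppose that for some $q$ the restriction of $\omega$ to $W^u_1(q)$ does not have
$C^\nu$ norm at most $C''$. By the Arzel\`a--Ascoli theorem, a small neighbourhood of
$q$ is then avoided at all these times, and we take it as $O_0$. We argue in the same
way for stable leaves.

\emph{The remaining case.} Now $\omega$ is uniformly $C^3$ along both foliations. It is
also Lipschitz along centre curves, as follows. Let $q,q'$ be the ends of a short centre
curve, and $d_j$ the length of its $j$-th preimage. Let $\epsilon_j$ be the norm on
$E^u(f^{-j}q')$ of the form $\omega(f^{-j}q)$, normalized to have norm one on $E^c$.
While $d_j$ is small,
\[
\epsilon_{j-1}\le\tfrac1{50}\lambda_c(f^{-j}q)\,\epsilon_j+Cd_j,\qquad
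d_{j-1}\ge\tfrac12\lambda_c(f^{-j}q)\,d_j ,
\]
and the coefficient of $\epsilon_j$ may also be taken at most $1/50$. Iterating until
$d_j$ ceases to be small, or indefinitely, gives $\epsilon_0\le Cd_0$. The same holds
for $E^s$. Two points at a small distance $t$ are joined, up to an error $t/2$, by
three legs of length $\cO(t)$ tangent to the three bundles. Repeating this shows that
$\omega$ is Lipschitz on $M$.

The form $\Omega(v,v')=(\nabla_v\omega)(v')-(\nabla_{v'}\omega)(v)$ on $E^u\times E^s$
is defined everywhere and is continuous. It equals $d\omega$ almost everywhere, so
$f^*\Omega$ is a bounded multiple of $\Omega$. If $\Omega\equiv0$, then $E^s\oplus E^u$
is Lipschitz and involutive almost everywhere. By Simi\'c's theorem \cite{Si} it is then
uniquely integrable, which contradicts accessibility. So $\Omega\not\equiv0$. From
\eqref{e:flat} and interpolation, $|\Omega(f^jp)|\le C_Ke^{Cj}\varrho^{K/2-2}$. We take
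$K$ large and $O_0=\{|\Omega|>\frac12\max|\Omega|\}$.
\end{proof}

\subsection{Regular points}\label{s:reg}
Recall that $h=e^{-n}$. We fix $\delta>0$ such that
\begin{equation}\label{e:delta}
K_0\delta\le\tfrac14,\qquad \lambda_c^j\le h^{-1/2}\ \text{ for }|j|\le2K_0\delta n,
\end{equation}
and put $\rho=h^{\delta/10}$. We work in a ball of radius $\cO(\rho)$, with coordinates
$(\xi,\eta,z)$ as above. A \emph{plaque} is a piece of leaf which is a graph over
$|\eta|\le20\rho$ (stable) or over $|\xi|\le20\rho$ (unstable). For a stable plaque $S$
and an unstable plaque $U$, let $t(S,U)$ be the height of $U$ above $S$, measured in
$z$, at the point where their projections to the $(\xi,\eta)$-space cross. We write
$S_q,U_q$ for the plaques through $q$.

We call $x\in U$ \emph{regular on $[k_1,k_2]$}, with constants $A,C_2,\epsilon$, if
there is a set $\cB\subset[k_1,k_2]$, omitting at most $\epsilon n$ integers, such that
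\begin{equation}\label{e:H}
|\phi(x_1)-\phi(x_2)|\le
C_2e^{A(b'-b)}\big(d(f^bx_1,f^bx_2)^\alpha\osc_{Q'}\phi+h^3\big).
\end{equation}
This is required for all $b\le b'$ in $\cB$, all $x_1,x_2\in I_b(x)$, all
$Q'\subset I_{b'}(x)$ such that $f^{b'}Q'$ contains a ball of radius $1/40$, and all
functions $\phi(q)=t(S_q,U')-t(S_q,U'')$, where $U',U''$ are unstable plaques.

\begin{prop}\label{p:reg}
There are a bundle $\cE$ as in \S\ref{s:rel} and $A\ge1$ with the following property.
For each small $\epsilon>0$ there is a closed set $\Lambda$ with $m(\Lambda)=0$, and for
each open $O\supset\Lambda$ there are $C_2,c$, such that for large $n$ the following
holds.

Let $U$ be a plaque not contained in $f\{\cC^*>\epsilon n\}$. Let $E_U$ be the set of
$x\in U$ which fail to be regular on some interval $[k_1,k_2]\subset[\delta n/2,2n]$
during which their orbit visits $O$ at most $\epsilon n/2$ times. Then $|E_U|\le h^c|U|$.
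\end{prop}

It is essential that $A$ does not depend on $\epsilon$.

\begin{proof}
\emph{The bundle.} Take $K$ with $\rho^{\alpha K/2}\le h^3$. Let $\mathcal J_q$ be the
space of $K$-jets of functions at $q$. Restriction to $W^s(q)$ maps it onto a space of
fixed dimension $N_0$. The $N_0$-th exterior power of this map is a linear form $\tau_1$
on $\bigwedge^{N_0}\mathcal J$, defined up to a scalar. Its kernel is invariant and
H\"older. We put $\cE=(\bigwedge^{N_0}\mathcal J)^{\otimes K}$ and take $\tau$
proportional to $\tau_1^{\otimes K}$.

In our coordinates, let $e(q)$ be the wedge product of the monomials in $\eta-\eta(q)$
of degree at most $K$. Replace one factor by a component of $(\xi,z)$, and call the
result $e'$. The ratios $\tau_1(e')/\tau_1(e)$ are the Taylor coefficients at $q$ of the
graph $S_q$. Up to $\cO(\rho^{K+1})$, the number $t(S_q,U')$ is a uniformly smooth
function of $q$ and of these coefficients. The coefficients vary by $\cO(\rho^\alpha)$
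in our ball, so we may replace this function by its Taylor polynomial of degree $K$ in
them. With $\sigma_0=e^{\otimes K}$, every $\phi$ in \eqref{e:H}, and also $\phi$ minus
any of its values, can therefore be written as
\begin{equation}\label{e:rep}
\tilde\phi+\cO(h^3),\qquad \tilde\phi=\tau(\sigma)/\tau(\sigma_0),
\end{equation}
where $\sigma$ is a uniformly smooth section of $\cE$ over $U$.

By assumption there is a relation $s$ of rank $r$, defined on $W^u_1(x)$ for all
$x\in U$, with $|s|\asymp1$ on $U$ and $\|s\|_{C^\nu}\le Ce^{\epsilon n}$. In a
trivialization of $\cE$, choose a constant complement to the subbundle which $s$
represents. Projecting $\sigma$ to this complement does not change $\tau(\sigma)$.
Replacing the projection by its Taylor polynomial of degree $K$ costs
$\cO((\rho e^{\epsilon n})^{K+1})=\cO(h^3)$.

So in \eqref{e:rep} we may take $\sigma\in V_0$, the space of polynomials of degree at
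most $K$ with values in the complement. Put $V=V_0\wedge s$. Its dimension $D$ is fixed,
and we take $\nu$ large enough for this $D$. Since $D>K$, we have
$\cC(V,x)\le C\epsilon n$ on $U$.

Apply Lemma \ref{l:often} to $V$ and to $\mathbb Rs$. For all $x$ outside a subset of
$U$ of relative volume $h^c$, both complexities are at most $C_1$ at all but
$\epsilon n/4$ times in $[\delta n/4,2n]$. We call these times \emph{tame}. There is
$r_1=r_1(C_1)>0$ such that at a tame time $j$ we have
$|f_*^js|\asymp|f_*^js(f^jx)|$ on $W^u_{r_1}(f^jx)$.

\emph{The set $\Lambda$.} Consider the sections $\varsigma$ of $\bigwedge^{r+1}\cE$ over
$W^u_1(q)$ with decomposable values, $\|\varsigma\|_{C^\nu}\le e^{C_1}$ and
$|T_q\varsigma|=1$. After decreasing $r_1$, none of them vanishes on an open subset of
$W^u_{r_1}(q)$. Fix $j_0$ with $e^{-j_0}\le r_1$. Fix $r_2$ such that $f^{-j_0}$ of any
unstable ball of radius $1/40$ contains a ball of radius $r_2$.

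Let $\Lambda$ be the set of $q$ for which one of these sections satisfies
$\iota_\tau\varsigma=0$ on a ball of radius $r_2$ in $W^u_{r_1}(q)$. It is closed, by
the Arzel\`a--Ascoli theorem. It has measure zero, by the choice of $r$ and $\nu$ and by
absolute continuity. By compactness again,
\begin{equation}\label{e:comp}
\sup|\iota_\tau\varsigma|\ge c\quad\text{on each such ball, if }q\notin O .
\end{equation}

\emph{Conclusion.} Subtract from $\phi$ one of its values on $Q'$, and use
\eqref{e:rep} with $\sigma\in V_0$. Put $\varsigma_j=f_*^j(\sigma\wedge s)$ and
\[
N_j=\frac{|T_{f^jx}\varsigma_j|}{|\tau(f_*^j\sigma_0)(f^jx)|\,|f_*^js(f^jx)|}.
\]
Then $N_{j+1}\ge e^{-A}N_j$, where $A$ depends only on $\cE$ and $D$. Invariance of
$\ker\tau$ gives
\[
\iota_\tau\varsigma_j=(\tilde\phi\circ f^{-j})\;\tau(f_*^j\sigma_0)\;f_*^js .
\]
By bounded distortion, $\log|\tau(f_*^j\sigma_0)|$ is uniformly H\"older on
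$W^u_1(f^jx)$. At a tame time $j$, the $C^\alpha$ norm of $\tilde\phi\circ f^{-j}$ on
$W^u_{r_1}(f^jx)$ is therefore at most $CN_j$. If also $f^jx\notin O$, then
\eqref{e:comp} shows that the supremum of its modulus on each ball of radius $r_2$ there
is at least $cN_j$.

Let $\cB$ consist of the integers $j+j_0\in[k_1,k_2]$ with $j$ tame and $f^jx\notin O$.
For $b\le b'$ in $\cB$ we obtain
\[
N_{b-j_0}\le e^{A(b'-b)}N_{b'-j_0}\le Ce^{A(b'-b)}(\osc_{Q'}\phi+h^3),
\]
and \eqref{e:H} follows.
\end{proof}

\section{Analysis near the trapped set}\label{s:near}

We now prove Proposition \ref{p:key}. We may assume that $n$ is large. Put $G=f_*^lg$
and $\Psi=f_*^{-l}w$, so that $\|G\|_u\le\|g\|_u$ and $\|\Psi\|_s\le\|w\|_s$.

Let $A$ be large enough for Proposition \ref{p:reg} applied to both $f$ and $f^{-1}$.
Put
\[
c_1=c_0\delta/4,\qquad \ell=\lceil\delta_1n\rceil,\qquad
N=\lceil100A/\alpha\rceil\ell,\qquad \tilde h=e^{-10A\ell},\qquad \zeta=h/\tilde h .
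\]
The remaining constants are chosen in the following order.
\begin{itemize}
\item We take $\delta_1$ so small that the factors $e^{CN}$ below are negligible against
the fixed powers of $h$ already introduced. In particular $\rho^\alpha\zeta\le he^{-2\ell}$.
\item We take $\epsilon\le\alpha\delta_1/(100A)$, small enough for Proposition
\ref{p:reg}.
\item We take an open set $O$ containing the sets $\Lambda$ for $f$ and for $f^{-1}$,
and a Lipschitz function $\psi_0\ge1_O$ with $\int\psi_0\,dm\le\epsilon/20$.
\item We take $\epsilon_1$ such that every probability measure within $\epsilon_1$ of $m$
charges $O_0$ and gives $\psi_0$ integral at most $\epsilon/10$.
\end{itemize}

\subsection{Reduction to pairs of plaques}
Take a partition of unity by functions $\chi$ which are supported in balls of radius
$\rho$, have bounded overlap, and satisfy $|d\chi|\le C/\rho$. We estimate
$\langle\Pi_nG,\chi\Psi\rangle$ by norms taken over a concentric ball of radius $C\rho$.
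The results are then summed using the Cauchy--Schwarz inequality.

Let $dS$ and $dU$ be Lebesgue measure on the transversals $\{\eta=0\}$ and $\{\xi=0\}$,
viewed as measures on plaques. Up to a constant and a factor $1+\cO(\rho^\alpha)$, we
have $dm=dS\,d\eta=dU\,d\xi$. By Poincar\'e's inequality we may replace $G$ and $\Psi$
by their averages $G(U)$ and $\Psi(S)$ over plaques. The errors are
$\cO(\rho)\|G\|_u$ and $\cO(\rho)\|\Psi\|_s$.

Now integrate the kernel of $\Pi_n$ over $S\times U$. The slopes of the plaques are
$\cO(\rho^\alpha)$. So, up to a constant factor and an error
$\cO(h^c)\|G\|_u\|\Psi\|_s$, we are left with
\begin{equation}\label{e:form}
\iint h^{-1}\varphi\big(t(S,U)/h\big)\,\chi(x_{S,U})\,G(U)\overline{\Psi(S)}\,dS\,dU .
\end{equation}
Here $\varphi\in C_c^\infty(\mathbb R)$ has integral zero. The points $x_{S,U}\in U$ and
$y_{S,U}\in S$ are the ends of a measurably chosen bridge.

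The kernel in \eqref{e:form} is dominated by the measure
$d\sP=h^{-1}1_{|t|\le Ch}\,dS\,dU$. A \emph{pair} will mean $\pi=(S_\pi,U_\pi)$ with
$|t(\pi)|\le Ch$ and $x_\pi\in\operatorname{supp}\chi$. An integer $k\in[\delta n/2,3n]$
is \emph{admissible} for a point $x$ if $h\lambda_c^j(x)\le h^{c_1}$ for $|j|\le k$. It
is admissible for $\pi$ if it is admissible for $x_\pi$.

Fix $U$ and a centre curve $\gamma$ through a point of $U$. A plaque $S$ meets
$W^u_\loc(\gamma)$ in one point. By sliding, the arc length parameter of that point is
$z(S)=t(S,U)(1+\cO(\rho^\alpha))$. Suppose that $k$ is admissible for $x\in U$, that
$x_{S,U}\in I_k(x)$ and that $|z(S)|\le C\zeta$. For a given value of $z(S)$, the
intersection points then lie in one Bowen ball of volume $\asymp|I_k(x)|$. Property (ii)
and absolute continuity give
\begin{equation}\label{e:meas}
dS\{S:\ z(S)\in E,\ x_{S,U}\in I_k(x)\}\le C|E|\,|I_k(x)|,
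\qquad E\subset[-C\zeta,C\zeta].
\end{equation}

In particular, let $\cZ$ be a set of pairs, each of which has an admissible $k$ with
$I_k(x_\pi)\subset Z$. By \eqref{e:meas} and Vitali's lemma,
\begin{equation}\label{e:cut}
\int_\cZ|G||\Psi|\,d\sP\le C\|1_ZG\|\,\|\Psi\| .
\end{equation}
The symmetric bound holds if $J_k(y_\pi)\subset Z$.

\subsection{The transverse phase}
Fix a pair $\pi=(S_0,U_0)$. For arbitrary plaques put $x(S)=x_{S,U_0}$ and
$y(U)=y_{S_0,U}$. For $x\in U_0$ and $y\in S_0$ put $\Delta(x,y)=t(S_x,U_y)$. There are
bridges from $S$ to $S_{x(S)}$, from $S_{x(S)}$ to $U_{y(U)}$, and from $U_{y(U)}$ to
$U$. Sliding the first and the last makes them consecutive. Therefore
\begin{equation}\label{e:model}
t(S,U)=t(S,U_0)+t(S_0,U)+\Delta(x(S),y(U))+\text{error},
\end{equation}
where the error is at most $C\rho^\alpha$ times the sum of the moduli of the three terms.

Let $\sD_\pi(k)$ be the supremum of $|\Delta|$ on $I_k(x_\pi)\times J_k(y_\pi)$. Sliding
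the bridge of $\pi$ shows that $\Delta(x_\pi,y)$ and $\Delta(x,y_\pi)$ both equal
$-t(\pi)(1+\cO(\rho^\alpha))$. It also shows that, for admissible $k$,
\begin{equation}\label{e:DD}
\sD_\pi(k)\le C\sD_{x_\pi}(k-1)+Ch,\qquad \sD_{x_\pi}(k)\le C\sD_\pi(k-1)+Ch .
\end{equation}

We call $\pi$ \emph{typical} if, for every admissible $k$, each orbit segment of $x_\pi$
of length $\ell$ within the times $[-k,k]$ has empirical measure within $\epsilon_1$ of
$m$. For a typical pair, Proposition \ref{p:low}, \eqref{e:delta} and \eqref{e:DD} give
$\sD_\pi(\lfloor\delta n\rfloor)\ge h^{1/2}>\zeta$. Let $k=k(\pi)$ be the least multiple
of $\ell$ with $k-\ell\ge\delta n$ and $\sD_\pi(k-\ell)\le\zeta/10$. Then
\begin{equation}\label{e:stop}
\sD_\pi(k-\ell)\le\zeta/10<\sD_\pi(k-2\ell),\qquad
h\lambda_c^j(x_\pi)\le h^{2c_1}\ \text{ for }|j|\le k .
\end{equation}

To see the last bound, let $k_*\le3n/2$ be the largest integer for which it holds. By
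\eqref{e:delta}, $k_*\ge2\delta n-1$. It suffices to show that
$\sD_\pi(k_*-2\ell)\le Ch$, since then $k\le k_*$. This is clear if
$k_*=\lfloor3n/2\rfloor$. Otherwise Lemma \ref{l:adm} gives
\[
\sD_{x_\pi}(k_*-2\ell-1)\le e^{C\ell-2c_0k_*}h^{1-2c_1}\le h ,
\]
and we apply \eqref{e:DD}.

\subsection{Discarding bad pairs}\label{s:bad}
We call a pair $\pi$ \emph{good} if the following three conditions hold.
\begin{enumerate}
\item[(a)] It is typical.
\item[(b)] Proposition \ref{p:reg} applies to $U_\pi$, and its time reversal applies to
$S_\pi$.
\item[(c)] With $k=k(\pi)$ and $c$ from that proposition, the sets $E_{U_\pi}$ and
$E_{S_\pi}$ have relative volume at most $h^{c/2}$ in $I_{k-2}(x_\pi)$ and
$J_{k-2}(y_\pi)$ respectively.
\end{enumerate}

\begin{lem}\label{l:bad}
The integral of $|G||\Psi|\,d\sP$ over the pairs which are not good, summed over $\chi$,
is bounded by the right hand side of \eqref{e:key1}. For $l\ge L'n$ it is also bounded
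by the right hand side of \eqref{e:key2}.
\end{lem}

\begin{proof}
Suppose that (a) fails. By Proposition \ref{p:uniq} and compactness, the offending
empirical measure is at distance at least some $\epsilon_2>0$ from $\cG^u$ or from
$\cG^s$. It changes by $\cO(1/\ell)$ along $I_k(x_\pi)$, along the bridge, and along
$J_k(y_\pi)$. In the first case, Lemma \ref{l:ld} shows that $I_k(x_\pi)$ lies in a
fixed union of $\cO(n)$ sets $f^iZ$, with $|i|\le3n$ and $Z$ $(u,h^c)$-thin. The second
case is symmetric. We apply \eqref{e:cut} and \eqref{e:thin}.

Suppose that (b) fails. Then a whole plaque is covered by the images under $f$ of the
sets of Lemma \ref{l:tail}, or by their time reversals. If half of its volume lies in
the thin sets, we use \eqref{e:thin} again. Otherwise half of it lies in a set $Z$ of
measure $\cO(e^{-2Ln})$. Such pairs have total $\sP$-measure $\cO(m(Z))$, so they
contribute $\cO(m(Z)^{1/2})\|g\|_\infty\|w\|$.

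This gives the bound \eqref{e:key2} for (a) and (b). All the sets involved have measure
$\cO(h^c)$, so the last argument also gives \eqref{e:key1} for every $l$.

Finally, by Vitali's lemma, the Bowen balls in which $E_U$ has relative volume greater
than $h^{c/2}$ cover at most $Ch^{c/2}|U|$. By \eqref{e:meas}, the pairs which fail only
(c) contribute $\cO(h^{c/4})\|G\|\|\Psi\|$.
\end{proof}

\subsection{Splitting into boxes}
Put $d_k^+(S,S')=\max_{0\le j\le k}d(f^jS,f^jS')$, using Hausdorff distance. Define
$d_k^-(U,U')$ using negative times. The \emph{box} of a good pair $\pi$, with $k=k(\pi)$,
is $\mathcal S_\pi\times\mathcal U_\pi$, where
\begin{align*}
\mathcal S_\pi&=\{S:\ d_k^+(S,S_\pi)\le1,\ |t(S,U_\pi)|\le\zeta\},\\
\mathcal U_\pi&=\{U:\ d_k^-(U,U_\pi)\le1,\ |t(S_\pi,U)|\le\zeta\}.
\end{align*}
If the distances $d_k^\pm$ are at most $25$, then (iii) gives $x(S)\in I_{k-1}(x_\pi)$
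and $y(U)\in J_{k-1}(y_\pi)$. So $|\Delta|\le\zeta/10$ in \eqref{e:model}. If in
addition the gaps are $\cO(\zeta)$, then by \eqref{e:stop} all the bridges have images
of length $\cO(h^{c_1})$ for $|j|\le k+N$.

For each of the boundedly many values of $k$, we select good pairs with $k(\pi)=k$ one
at a time. Each is taken outside the boxes already selected for that $k$, and we continue
as long as possible. We claim that for any $S$, $U$ and $k$,
\begin{equation}\label{e:pack}
\#\{\pi\text{ selected}:\ k(\pi)=k,\ d_k^+(S_\pi,S)\le10,\ d_k^-(U_\pi,U)\le10,\
|t(S_\pi,U)|\le3\zeta\}\le C .
\end{equation}
Indeed, use \eqref{e:model} based at one of these pairs, $(S_0,U_0)$. It shows that the
triples
\[
\big(f^kx(S_\pi),\ f^{-k}y(U_\pi),\ t(S_\pi,U_0)/\zeta\big)
\]
lie in a bounded set. If two of them were within $1/10$, the same formula would put each
of the two pairs in the box of the other. This proves \eqref{e:pack}, and shows that the
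selection terminates.

Order the selected boxes by increasing $k$. Suppose that the box of $\pi$ meets that of
an earlier $\pi'$. Then \eqref{e:model}, based at $\pi'$, gives
$|t(S_{\pi'},U_\pi)|\le3\zeta$. By \eqref{e:pack}, each box meets boundedly many earlier
ones. After removing them, what is left is a disjoint union of boundedly many
\emph{product} sets. These product sets are disjoint and cover all good pairs.

For fixed $U$, \eqref{e:pack} also shows that the balls $I_{k(\pi)}(x_{S_\pi,U})$ with
$U\in\mathcal U_\pi$ have bounded overlap in $U$. Together with the symmetric statement,
this gives
\begin{equation}\label{e:sum}
\sum_\pi|I_{k(\pi)}(x_\pi)|\,\|G\|^2_{L^2(\mathcal U_\pi)}\le C\|G\|^2,\qquad
\sum_\pi|J_{k(\pi)}(y_\pi)|\,\|\Psi\|^2_{L^2(\mathcal S_\pi)}\le C\|\Psi\|^2 .
\end{equation}
Proposition \ref{p:key} follows from Lemma \ref{l:bad}, \eqref{e:sum} and the next lemma.

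\subsection{The estimate in one box}

\begin{lem}
Let $\mathcal R$ be a product subset of the box of a good pair $\pi$, and let $k=k(\pi)$.
The part of \eqref{e:form} over $\mathcal R$ is bounded by
\[
Ch^c|I_k(x_\pi)|^{\frac12}|J_k(y_\pi)|^{\frac12}
\|G\|_{L^2(\mathcal U_\pi)}\|\Psi\|_{L^2(\mathcal S_\pi)}
+C\int_{\mathcal R\cap\{\mathrm{not\ typical}\}}|G||\Psi|\,d\sP .
\]
\end{lem}

\begin{proof}
We absorb the two factors of $\mathcal R$ into $G$ and $\Psi$. Splitting into boundedly
many pieces, we may assume that $x(S)\in X$ and $y(U)\in Y$, where
$X\subset I_{k-2}(x_\pi)$ and $Y\subset J_{k-2}(y_\pi)$ are cubes of level $k$. By
\eqref{e:stop}, $k+N$ is admissible throughout the box. We refer to cubes of level $k+N$
as \emph{cells}.

If $X'\subset X$ and $Y'\subset Y$ are unions of cells, then \eqref{e:meas} and Schur's
test give
\begin{equation}\label{e:schur}
\int_{x(S)\in X',\ y(U)\in Y'}|G||\Psi|\,d\sP
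\le C|X'|^{\frac12}|Y'|^{\frac12}\|G\|_{L^2(\mathcal U_\pi)}\|\Psi\|_{L^2(\mathcal S_\pi)} .
\end{equation}
So errors in the kernel of relative size $h^c$ are harmless. In particular we may treat
$\chi$ as a constant.

Let $X_g$ be the union of the cells of $X$ which contain a point that is regular on
$[k-3\ell,k+N]$. Define $Y_g$ symmetrically. Any other cell either lies in $E_{U_\pi}$,
or contains a point with more than $\epsilon n/2$ visits to $O$ during these times. Cells
of the first kind are handled by (c) and \eqref{e:schur}. If $x(S)$ lies in a cell of the
second kind, then the Birkhoff sum of $\psi_0$ at $x_{S,U}$ over these times exceeds
$\epsilon n/2-C$. So $(S,U)$ is not typical. We may therefore restrict to
$X_g\times Y_g$.

\emph{Oscillation of the phase.} For sets $I,J$ put
\[
\Osc(I,J)=\sup_{x,x'\in I,\ y,y'\in J}
|\Delta(x,y)-\Delta(x',y)-\Delta(x,y')+\Delta(x',y')| .
\]
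Let $x\in X$ and $y\in Y$ be regular, with sets of times $\cB$ and $\cA$. Write
$Q_b=Q_b(x)$ and $Q'_a=Q_a(y)$. For $b\le b'$ in $\cB$, any set $J$, and any cube
$\tilde Q\subset Q_b$ of level $b+i$, \eqref{e:H} gives
\begin{equation}\label{e:two}
\begin{gathered}
\Osc(I_b(x),J)\le Ce^{A(b'-b)}\Osc(Q_{b'},J)+h^2,\\
\Osc(\tilde Q,J)\le Ce^{-\alpha i}\Osc(Q_b,J)+h^2 .
\end{gathered}
\end{equation}
The same inequalities hold in the second variable.

Let $e^{-\ell}\le h|\theta|\le e^\ell$, and put $\Omega(a,b)=|\theta|\Osc(Q_b,Q'_a)$.
Both $\cB$ and $\cA$ meet $[k-3\ell,k-2\ell-1]$. For $b$ in this interval we have
$I_b(x)\supset I_{k-2\ell}(x_\pi)$, and similarly in the second variable. So the lower
bound in \eqref{e:stop} and the first inequality in \eqref{e:two} give
\[
\Omega(a,b)\ge c|\theta|e^{-8A\ell}\zeta>1
\qquad\text{for }a\in\cA\cap[k,k+\ell],\ b\in\cB\cap[k,k+\ell].
\]
The upper bound in \eqref{e:stop} and the second inequality in \eqref{e:two} give
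\begin{equation}\label{e:fine}
\Osc(Q_b,J_{k-\ell}(y_\pi))\le he^{-2\ell}\qquad\text{for }b\ge k+N/4 .
\end{equation}

For $a\in\cA\cap[k,k+\ell]$, let $b(a)\le k+N/2$ be the least $b\ge k$ in $\cB$ with
$\Omega(a,b)\le1$. Let $\varkappa(b)$ be the distance from $b\in\cB$ to the preceding
element of $\cB$. By \eqref{e:two},
\[
ce^{-A\varkappa(b(a))}\le\Omega(a,b(a))\le1 .
\]
Since $\Omega$ decays exponentially in $a$, each value $b$ is taken at most
$C+A\varkappa(b)/\alpha$ times.

Fix a large constant $\varkappa_0$. The numbers $\varkappa(b)$ exceeding $\varkappa_0$
have sum at most $2\epsilon n$. They therefore account for at most
$4A\epsilon n/\alpha\le\ell/10$ values of $a$. This is where we use that $A$ is
independent of $\epsilon$. From the remaining values we extract $cN$ couples $(a,b(a))$,
with distinct $a$ and distinct $b(a)$, such that $c\le\Omega(a,b(a))\le1$. By
\eqref{e:two}, the corresponding rectangles are oscillating for $\theta\Delta$ in the
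sense of the Appendix. The constants do not depend on $n$ or $\theta$.

\emph{Fourier transform along the centre.} Choose one point in each cell, regular if
possible. Let $\bar\Delta$ be the step function given by the values of $\Delta$ at these
points. By \eqref{e:two}, the rectangles found above are also oscillating for
$\theta\bar\Delta$. Lemma \ref{l:bil} shows that the kernel
\[
1_{X_g}(x)\,e^{i\theta\bar\Delta(x,y)}\,1_{Y_g}(y)
\]
defines an operator $L^2(Y)\to L^2(X)$ of norm at most $Ch^c(|X||Y|)^{1/2}$.

Recall that $\Delta(x_\pi,\bullet)$ and $\Delta(\bullet,y_\pi)$ are constant up to
$\cO(h\rho^\alpha)$. With \eqref{e:fine} and its counterpart in $y$, this gives
$\Delta=\bar\Delta+\cO(he^{-2\ell})$ on $X_g\times Y_g$. By \eqref{e:model} we may then
replace $t(S,U)$ in the kernel by
\[
z(S)+z(U)+\bar\Delta(x(S),y(U)).
\]
Here $z(S)$ is taken relative to $U_\pi$, and $z(U)$ is defined symmetrically relative
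to $S_\pi$.

By \eqref{e:meas}, the image of $dS$ under $S\mapsto(z(S),\text{ cell of }x(S))$ has
bounded density with respect to the product measure. The same holds for $dU$. So it is
enough to bound the kernel $h^{-1}\varphi((z+z'+\bar\Delta(x,y))/h)$ as an operator from
$L^2(\mathbb R\times Y_g)$ to $L^2(\mathbb R\times X_g)$. By Plancherel's theorem its
norm is at most
\[
\sup_\theta\,|\hat\varphi(h\theta)|\;\|1_{X_g}e^{i\theta\bar\Delta}1_{Y_g}\| .
\]
For $e^{-\ell}\le h|\theta|\le e^\ell$ we use the bound just proved. For other $\theta$
we use the trivial bound $(|X||Y|)^{1/2}$, together with
$|\hat\varphi(h\theta)|\le Ce^{-\ell}$, which holds because $\hat\varphi(0)=0$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:end}

We derive an operator renewal equation. For the use of such equations in dynamics see
\cite{Sa}.

Let $\sA^*$ be the averaging operator over $W^s_1(q)$ defined by a smooth bump function,
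normalized so that $\sA^*1=1$. Then $\|\sA^*w\|_s\le C\|w\|$. Its adjoint $\sA$ maps
$C^1$ to a H\"older space, since the leaves and the conditional densities are H\"older.
Let $P_k$, $k\ge0$, be the spectral projector of $(1-\Delta_M)^{1/2}$ onto
$[e^k,e^{k+1})$, where $\Delta_M$ is the Laplacian associated with the metric and $m$.
We have
\[
\|P_kg\|_\infty\le Ce^{dk/2}\|g\|,\qquad \|f_*^kP_kg\|_u\le C\|g\| .
\]
For a large integer $L_1$ put $l_k=L_1(k+1)$ and
\[
R_k=\sM_{\lceil k/2\rceil}f_*^{l_k}P_k,\qquad
R_k'=\sA f_*^{l_k}(1-\sM_{\lceil k/2\rceil})f_*^{l_k}P_k .
\]

We claim that $\|R'_k\|_{L^2\to L^2}\le Ce^{-ck}$. Write
$1-\sM_{\lceil k/2\rceil}=\sum_{n>\lceil k/2\rceil}\Pi_n$, and apply Proposition
\ref{p:key} to $f_*^kP_kg$ and $f_*^{-k}\sA^*w$, with $l=l_k-k$. For $n\ge dk/\beta$,
\eqref{e:key1} gives the bound $Ce^{-\beta n/2}$. For smaller $n$ we use \eqref{e:key2}
with $L=d+1$, which is allowed if $L_1$ is large. Summing over $n$ proves the claim.

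The operator $R_k'$ also maps $L^2$ to a fixed Sobolev space of positive order, with norm
$\cO(e^{Ck})$. By interpolation, for small $\gamma>0$,
\[
\|R_k'\|_{H^\gamma\to H^\gamma}\le Ce^{-ck},\qquad
\|R_k\|_{H^\gamma\to H^\gamma}\le Ce^{-\gamma k/2},
\]
where the second bound is immediate. These operators have finite rank. Hence
\[
R(z)=\sum_{k\ge0}\big(z^{l_k}R_k+z^{2l_k}R_k'\big)
\]
is a holomorphic family of compact operators on $H^\gamma$ in a disc of radius greater
than one, and $R(0)=0$.

Let $\psi\in C^1$ be real, with mean zero and $\|\psi\|_{C^1}\le1$. Put
$v_l=\psi\circ f^l$ for $l\ge0$, and $v_l=0$ for $l<0$. Since
$\|\sA^*v_l-v_l\|\le Ce^{-l}$, we have
\[
\langle P_kg,v_l\rangle=\langle R_kg,v_{l-l_k}\rangle+\langle R_k'g,v_{l-2l_k}\rangle
+\cO\big(\min(1,e^{2l_k-l})\big)\|P_kg\| .
\]
The errors sum over $k$ to $\cO(e^{-cl})\|g\|_{H^\gamma}$. So the $H^{-\gamma}$-valued
function $v(z)=\sum z^lv_l$ satisfies
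\[
(1-R(z)^t)\,v(z)=e(z),\qquad |z|<1,
\]
where $e(z)$ is holomorphic and bounded in a disc of radius greater than one, uniformly
in $\psi$.

By the analytic Fredholm theorem, $v(z)$ continues meromorphically to such a disc. Its
poles lie in a discrete set independent of $\psi$. Mixing and the compactness of
$L^2\subset H^{-\gamma}$ give $\|v_l\|_{H^{-\gamma}}\to0$, so $v$ has no pole on the unit
circle. Cauchy's formula on a slightly larger circle gives
$\|v_l\|_{H^{-\gamma}}\le Ce^{-\kappa l}$. This proves \eqref{e:mix} for $C^1$ functions,
and the H\"older case follows by mollification. \qed

\appendix
\section{An oscillatory estimate on trees}

The following lemma is a form of Dolgopyat's cancellation argument \cite{D1}. A related
estimate for regular fractal measures is proved by Dyatlov--Jin \cite{DJ}. Here we assume
oscillation at only a positive proportion of the levels, and nothing at the others.

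Let $X,Y$ be finite probability spaces. Each has nested partitions into cubes of levels
$0,\dots,N$, running from the trivial partition to the partition into points. Each cube
has at least $\sigma$ times the measure of its parent, where $\sigma\in(0,1)$. Given
$\Phi:X\times Y\to\mathbb R$, define $\Osc(I,J)$ as in \S\ref{s:near}, with $\Phi$ in
place of $\Delta$. A rectangle $I\times J$ of levels $b,a\le N/2$ is \emph{oscillating}
if
\[
\sigma\le\Osc(I,J)\le1,\qquad \Osc(I',J)+\Osc(I,J')\le\sigma^{-1}e^{-\sigma i}
\]
for all cubes $I'\subset I$ and $J'\subset J$ lying $i$ levels lower. (Beyond level $N$
the cubes are points.)

\begin{lem}\label{l:bil}
Suppose that every point of $X_g\times Y_g$ lies in $\sigma N$ oscillating rectangles
with distinct levels $a$ and distinct levels $b$. Then the operator $L^2(Y)\to L^2(X)$
with kernel $1_{X_g}e^{i\Phi}1_{Y_g}$ has norm at most $Ce^{-\beta N}$, where $C,\beta>0$
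depend only on $\sigma$.
\end{lem}

\begin{proof}
Suppose that the norm exceeds $e^{-\beta N}$, with $\beta$ small and $N$ large. Bound it
by the fourth Schatten norm. This gives $y_0$ such that the functions
$F^y=1_{X_g}e^{i\Phi(\bullet,y)-i\Phi(\bullet,y_0)}$ satisfy
\[
\int_{Y_g}|\avg_XF^y|^2\,dy\ge e^{-4\beta N}.
\]

Fix $y$. Let $M_j$ be the martingale of averages of $F^y$ over cubes of level $j$, with
$M_j=F^y$ for $j\ge N$. For a cube $I$ of level $j$ put $M_I=\avg_IF^y$ and
\[
W_I=(1-e^{-\sigma})\sum_{i\ge0}e^{-\sigma i}\avg_I|M_{j+i}|^2\ \ge\ |M_I|^2 .
\]
The mean of $W$ over the children of $I$ equals $W_I+(e^\sigma-1)(W_I-|M_I|^2)$. Call $I$
\emph{steady} for $y$ if $W_I-|M_I|^2<\epsilon W_I$, where $\epsilon=\epsilon(\sigma)$ is
small. For a steady cube, $M_I\ne0$ and
\begin{equation}\label{e:steady}
\avg_I|M_{j+i}-M_I|^2\le C\epsilon e^{\sigma i}|M_I|^2 .
\end{equation}

Let $u(x,y)$ be the number of cubes of level less than $N$ which contain $x$ and are not
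steady for $y$. At each such cube the mean of $W$ grows by a factor at least
$1+\sigma\epsilon$, and at the other cubes it does not decrease. At level $N$ we have
$W=1_{X_g}$. Therefore
\[
\iint_{X_g\times Y_g}(1+\sigma\epsilon)^{-u(x,y)}\,dx\,dy\ge e^{-4\beta N}.
\]
So for some $x\in X_g$ we have $u(x,y)\le C\beta N$ on a subset of $Y_g$ of measure at
least $e^{-4\beta N}/2$. By the pigeonhole principle, this subset contains a set $Y_1$ on
which the set of unsteady levels along $x$ is constant, and whose measure is at least
$e^{-\beta'N}$. Here $\beta'\to0$ as $\beta\to0$.

Fix $i_0$ with $\sigma^{-1}e^{-\sigma i_0}\le\sigma/10$. Call a cube of $Y$ \emph{porous}
if one of its subcubes $i_0$ levels lower misses $Y_1$. The points of $Y_1$ which lie in
at least $\sigma N/2$ porous cubes have measure at most
$i_0(1-\sigma^{i_0})^{\sigma N/(2i_0)}$. For small $\beta$ this is less than
$e^{-\beta'N}$, so some $y\in Y_1$ lies in fewer porous cubes. Among the oscillating
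rectangles containing $(x,y)$, there is then one, $I\times J$, such that $J$ is not
porous and $I$ is steady for every point of $Y_1$.

Since $J$ is not porous, there are $y_1,y_2\in Y_1\cap J$ such that
$\phi=\Phi(\bullet,y_1)-\Phi(\bullet,y_2)$ has oscillation between $\sigma/2$ and $1$ on
$I$. On subcubes $i_0$ levels lower its oscillation is at most $\sigma/10$. Hence
$|\avg_Ie^{i\phi}|\le1-c(\sigma)$.

Now $F^{y_1}=e^{i\phi}F^{y_2}$. Expanding both factors in martingale differences and
using \eqref{e:steady}, we get
\[
\big|M_I^{y_1}-M_I^{y_2}\avg_Ie^{i\phi}\big|
\le C\sum_{i\ge0}e^{-\sigma i}\big(\epsilon e^{\sigma i}\big)^{1/2}|M_I^{y_2}|
\le C\sqrt\epsilon\,|M_I^{y_2}| .
\]
For small $\epsilon$ this gives $|M_I^{y_1}|<|M_I^{y_2}|$. Exchanging $y_1$ and $y_2$
gives the opposite inequality, a contradiction.
\end{proof}

\end{document}
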